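# Thomason model structures on strict $n$-categories for all $n\le\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Ara and Maltsiniotis that strict $n$-categories carry a Thomason model structure, Quillen equivalent to simplicial sets, for every $n\le\infty$. For $n\ge2$, one barycentric subdivision suffices in place of the conjectured two, and this is optimal. We also classify the basic localizers of $n$-categories, prove that the Thomason equivalences form the smallest one, and construct a model structure for each accessible one.

## 1. Introduction

All higher categories and functors are strict. Let $N\colon n\text{-Cat}\to\mathrm{sSet}$ be Street's nerve [Str], and let $c_n$ be its left adjoint. An $n$-functor $u$ is a *Thomason equivalence* if $Nu$ is a weak homotopy equivalence. A *sieve* in a poset is a downward closed subset.

### Previous results

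For $n=1$, Thomason [T2] transferred the Kan–Quillen model structure to $\mathrm{Cat}$ along $\mathrm{Ex}^2N$. Cisinski proved Grothendieck's conjecture that the Thomason equivalences form the smallest basic localizer of $\mathrm{Cat}$ [C1]. He also constructed a model structure for every accessible basic localizer [C2].

For $n=2$, the model structure is due to Ara and Maltsiniotis [AM1], and the Quillen equivalence uses a theorem of Chiche. Chiche [Ch] classified the basic localizers of $2\text{-Cat}$, and Ara [A] constructed the corresponding model structures.

For $3\le n\le\infty$, Ara and Maltsiniotis conjectured that the model structure exists and is Quillen equivalent to simplicial sets [AM1, AM2]. They reduced its existence to two conditions.

* **(d′)** If a sieve $E'\subset E$ has a retraction which is right adjoint to the inclusion, then every pushout of $c_nNE'\to c_nNE$ is a Thomason equivalence.
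* **(e)** For every poset $E$, the unit $NE\to Nc_nNE$ is a weak equivalence.

They proved (e) in [AM2], and Gagna [Ga] proved that $N$ induces an equivalence of homotopy categories. To my knowledge, condition (d′) and the existence of the model structure have remained open for every $n\ge3$; see for instance [Gu]. The theorem of Fiore and Paoli [FP] concerns the different setting of $n$-fold categories.

### New results

**Theorem A.** *Let $2\le n\le\infty$ and $m\ge1$. There is a proper combinatorial model structure on $n\text{-Cat}$ whose weak equivalences are the Thomason equivalences, and whose fibrations are the maps $u$ such that $\mathrm{Ex}^mNu$ is a Kan fibration. The adjunction*
$$c_n\mathrm{Sd}^m:\mathrm{sSet}\rightleftarrows n\text{-Cat}:\mathrm{Ex}^mN$$
*is a Quillen equivalence.*

The case $m=2$ is the conjecture. The case $m=1$ is new even for $n=2$. The statement fails for $m=0$, and for $m=n=1$ (Remark 4.2).

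Theorem A follows from a gluing theorem.

**Theorem B.** *Let $2\le n\le\infty$. Let $A\to B$ be either the nerve of a sieve inclusion of posets, or the image under $\mathrm{Sd}$ of a monomorphism of simplicial sets. For every $n$-category $C$ and every map $A\to NC$, the canonical map*
$$NC\sqcup_AB\longrightarrow N\big(C\sqcup_{c_nA}c_nB\big)\tag{1}$$
*is a weak homotopy equivalence.*

This gives (d′), and indeed the same conclusion for any sieve whose nerve is a weak equivalence. Taking $A$ and $C$ empty recovers (e). Neither (e) nor Gagna's theorem is used in the proof.

In §5 we transcribe Grothendieck's axioms for a basic localizer to $n\text{-Cat}$. For $n=\infty$ we add closure under sequential colimits.

**Theorem C.** *For $1\le n\le\infty$, the map $W\mapsto W\cap\mathrm{Cat}$ is a bijection from the basic localizers of $n\text{-Cat}$ to those of $\mathrm{Cat}$. The Thomason equivalences form the smallest basic localizer of $n\text{-Cat}$.*

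A basic localizer is *accessible* if it is generated by a set of maps.

**Corollary D.** *Let $2\le n\le\infty$. Every accessible basic localizer $W$ of $n\text{-Cat}$ is the class of weak equivalences of a left proper combinatorial model structure with the cofibrations of Theorem A. Through the adjunction of Theorem A, these structures model exactly the combinatorial left Bousfield localizations of $\mathrm{sSet}$. The structure is right proper if and only if $W$ is generated by a set of maps to the terminal object.*

The idea behind Theorem B is as follows. Attach to $C$ a cone on a poset $L$. When $n\ge2$, the result maps to the $2$-category $\Sigma L$ with two objects and hom-poset $L$. Coverings of $L$ by sieves then induce coverings of the nerve of the pushout. This reduces the problem to the case where $L$ has a greatest element, and there one can write down a deformation retraction.

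## 2. Preliminaries

The category $n\text{-Cat}$ is locally presentable, and is closed under limits and colimits in $\infty\text{-Cat}$. Its inclusion has a left adjoint $\tau_n$, and $c_n=\tau_nc_\infty$. We write $e$ for the terminal object, $D_q$ for the free-standing $q$-cell, and $\partial D_q$ for its boundary.

With $n$ fixed, put $\mathcal O(P)=c_nNP$ for a poset $P$, and $\mathcal O_k=\mathcal O([k])$. Thus $(NC)_k=\mathrm{Hom}(\mathcal O_k,C)$. The $\mathcal O_k$ are connected and finitely presentable, so $N$ preserves coproducts and filtered colimits. We write $P^{\triangleright}=P\sqcup\{y\}$ for $P$ with a new greatest element.

We use four standard facts.

**(F1)** [Ste], [AM2, §§8–9]. Let $X$ be a simplicial subset of the nerve of a poset. Its normalized chain complex $KX$ is a strong Steiner complex, and $c_\infty X\cong\nu KX$ naturally. Here $\nu$ is Steiner's functor, which acts on augmented chain maps sending basis elements to sums of basis elements. The $\infty$-category $c_\infty X$ is freely generated by one $q$-cell $\langle a_0\dots a_q\rangle$ for each nondegenerate $q$-simplex. For $q\ge2$, this cell has $1$-source $\langle a_0a_q\rangle$, and its $1$-target is the composite of the edges $\langle a_ia_{i+1}\rangle$.

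**(F2)** [AM3, Appendix A]. The Gray tensor product $\otimes$ is a biclosed monoidal structure on $\infty\text{-Cat}$ with unit $e$. For strong Steiner complexes, $\nu K\otimes\nu K'\cong\nu(K\otimes K')$ naturally. Since the unit is terminal, there is a natural map $X\otimes Y\to X\times Y$.

**(F3)** [AM3, Appendices A, B]. Let $(-)^Z$ be the right adjoint of $-\otimes Z$. If $Y$ is an $n$-category, so is $Y^Z$. The fibre of $(\mathrm{ev}_0,\mathrm{ev}_1)\colon Y^{[1]}\to Y\times Y$ over $(a,b)$ is, up to duality, the hom $(n-1)$-category $Y(a,b)$.

A *transformation* $f\Rightarrow g$ is a map $X\otimes[1]\to Y$, or equivalently $X\to Y^{[1]}$, with ends $f$ and $g$. It is *trivial* if it factors through the projection $X\otimes[1]\to X$. Transformations compose by means of $Y^{[2]}=Y^{[1]}\times_YY^{[1]}$. By (F3), a transformation $f\Rightarrow g$ induces one $\tau_nf\Rightarrow\tau_ng$.

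**(F4)** Cf. [AM4, Appendix A]. The Alexander–Whitney diagonal gives, by (F2), a natural map $NX\times NY\to N(X\otimes Y)$ compatible with the unit. Hence a transformation $f\Rightarrow g$ gives a simplicial homotopy from $Nf$ to $Ng$.

Call $i\colon A\to B$ a *deformation retract* if there are a map $r$ with $ri=1$ and a transformation $ir\Rightarrow1$ or $1\Rightarrow ir$. Call it *strong* if the transformation is trivial on $A$. By (F4), deformation retracts are Thomason equivalences.

**Lemma 2.1.** *Strong deformation retracts are stable under pushout.*

*Proof.* Let $H\colon B\to B^{[1]}$ be the transformation, let $f\colon A\to C$ be a map, and put $B'=C\sqcup_AB$. The retraction $B'\to C$ is $(1_C,fr)$. The map $B\to B^{[1]}\to (B')^{[1]}$ and the trivial transformation $C\to (B')^{[1]}$ agree on $A$. They glue to the required transformation. ∎

**Lemma 2.2.**

1. *If the poset $S$ has a greatest element, then $\mathcal O(S)\to\mathcal O(S^\triangleright)$ is a strong deformation retract, with $ir\Rightarrow1$.*
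2. *The inclusion $\{0\}\to\mathcal O_k$ is a strong deformation retract, with $ir\Rightarrow1$.*
3. *The inclusion $\{k\}\to\mathcal O_k$ is a strong deformation retract, with $1\Rightarrow ir$.*

*Proof.* By truncation we may assume $n=\infty$. Let $f,g\colon P\to P$ be monotone. By (F1) and (F2), a transformation $\mathcal O(f)\Rightarrow\mathcal O(g)$ is obtained from any degree one endomorphism $h$ of $KNP$ that sends basis elements to basis elements or zero and satisfies
$$dh-hd=(-1)^p(g-f)\quad\text{in degree }p.\tag{2}$$
The transformation is trivial on any subposet on whose chains $h$ vanishes. We write simplices as words, and read a word with a repeated letter as zero.

For part 1, let $s$ be the greatest element of $S$. Let $f$ fix $S$ and send $y$ to $s$, and let $g=1$. Let $h$ vanish on the chains of $S$, and put
$$h(\alpha y)=\alpha sy$$
for each increasing word $\alpha$ in $S$, possibly empty. Suppose $\alpha$ has $p$ letters, and let $\partial\alpha$ be the alternating sum of the words obtained by deleting one letter. Then
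$$dh(\alpha y)=(\partial\alpha)sy+(-1)^p(\alpha y-\alpha s),\qquad hd(\alpha y)=(\partial\alpha)sy.$$
So (2) holds.

For part 2, let $r_j(t)=\min(t,j)$ on $[k]$. Part 1 with $S=[j-1]$ gives a transformation $\mathcal O(r_{j-1})\Rightarrow\mathcal O(r_j)$ which is trivial at $0$. Compose these for $j=1,\dots,k$.

For part 3, take $f=1$, $g$ constant at $k$, and $h(\alpha)=\alpha k$. In degree $p\ge1$ we have $d(\alpha k)=(d\alpha)k-(-1)^p\alpha$. In degree $0$ we have $d(\alpha k)=k-\alpha$. So (2) holds, and $h(k)=0$. ∎

## 3. The gluing theorem

In this section $n\ge2$.

For a poset $L$, let $\Sigma L$ be the $2$-category with objects $0,1$ and
$$\Sigma L(0,1)=L,\qquad \Sigma L(1,0)=\varnothing,\qquad\Sigma L(0,0)=\Sigma L(1,1)=e.$$
For a map $X\to\Sigma L$ and a sieve $S\subset L$, put
$$X|_S=X\times_{\Sigma L}\Sigma S\subset X.$$

**Lemma 3.1.** *For sieves $S,T\subset L$, we have, inside $NX$,*
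$$N(X|_{S\cup T})=N(X|_S)\cup N(X|_T),\qquad N(X|_{S\cap T})=N(X|_S)\cap N(X|_T).$$

*Proof.* Since $N$ preserves pullbacks, it suffices to treat $X=\Sigma L$. Let $\sigma\colon\mathcal O_k\to\Sigma L$ be a simplex. If it is constant on objects, it factors through $\Sigma\varnothing$.

Otherwise there is $p<k$ such that $\sigma$ sends $0,\dots,p$ to $0$ and the other vertices to $1$. For $i\le p<j$, put $\ell(i,j)=\sigma\langle ij\rangle\in L$. A path from a vertex $\le p$ to a vertex $>p$ contains exactly one such edge, so its image is one of the $\ell(i,j)$. The possibly degenerate triangles $(i,p,j)$ and $(p,p+1,j)$ give
$$\ell(i,j)\le\ell(p,j)\le\ell(p,p+1).$$
Thus, for any sieve $S$, the simplex $\sigma$ factors through $\Sigma S$ if and only if $\ell(p,p+1)\in S$. Both formulas follow. ∎

The next lemma is the analogue, one dimension higher, of a property of ordinary sieves used in [AM1, §2].

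**Lemma 3.2.** *The functor $X\mapsto X|_S$, from $\infty$-categories over $\Sigma L$ to $\infty$-categories, preserves colimits.*

*Proof.* Compose with the monotone map $L\to[1]$ whose fibre over $0$ is $S$. This reduces us to $L=[1]$ and $S=\{0\}$. It then suffices to construct a right adjoint $R$ to the restriction functor
$$\infty\text{-Cat}/\Sigma[1]\longrightarrow\infty\text{-Cat}/\Sigma\{0\}.$$

For an $\infty$-category $Z$, form $Z^+$ by adding an object $\top$ with $Z^+(z,\top)=e$ for all $z$, and $Z^+(\top,z)=\varnothing$ for $z\neq\top$. Map $Z^+$ to $[1]$ by sending $Z$ to $0$ and $\top$ to $1$. The definition gives the following property.

$(*)$ *If $M\to[1]$ has fibre $M_0$ over $0$, then every map $M_0\to Z$ extends uniquely to a map $M\to Z^+$ over $[1]$.*

Given $Y\to\Sigma\{0\}$, let $RY$ have the same objects as $Y$. Put $RY(a,b)=Y(a,b)^+$ if $a$ lies over $0$ and $b$ lies over $1$. Put $RY(a,b)=Y(a,b)$ otherwise.

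In any composable string of homs, at most one has been modified. Hence $(*)$ extends the composition maps of $Y$ uniquely to $RY$, and uniqueness gives the associativity and unit laws. The maps $Y(a,b)^+\to[1]$ define $RY\to\Sigma[1]$.

By $(*)$ again, a map $X|_{\{0\}}\to Y$ over $\Sigma\{0\}$ extends uniquely on each hom. By uniqueness, these extensions respect composition. They therefore form the unique extension $X\to RY$ over $\Sigma[1]$. ∎

Now let $L$ be finite. Using (F1), define $c_\infty N(L^\triangleright)\to\Sigma L$ as follows. Send $c_\infty NL$ to the object $0$, and set
$$y\mapsto1,\qquad\langle ay\rangle\mapsto a,\qquad\langle aby\rangle\mapsto(a\le b).$$
Send the higher generators to identities. This is possible because parallel $2$-cells of $\Sigma L$ are equal. Since $n\ge2$, we obtain a map $\mathcal O(L^\triangleright)\to\Sigma L$.

Let $\mathcal O(L)\to C$ be any map of $n$-categories, and put
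$$E=C\sqcup_{\mathcal O(L)}\mathcal O(L^\triangleright).$$
Map $E$ to $\Sigma L$ by sending $C$ to the object $0$.

**Lemma 3.3.** *For every sieve $S\subset L$, the canonical map $C\sqcup_{\mathcal O(S)}\mathcal O(S^\triangleright)\to E|_S$ is an isomorphism.*

*Proof.* Put
$$Q=c_n\big(NL\cup N(S^\triangleright)\big)=\mathcal O(L)\sqcup_{\mathcal O(S)}\mathcal O(S^\triangleright).$$
It maps into $\Sigma S$, so $Q|_S=Q$. By (F1), the map $Q\to\mathcal O(L^\triangleright)$ is a finite composite of pushouts of maps $\tau_n\partial D_q\to\tau_nD_q$. There is one for each chain $a_0<\dots<a_{q-1}<y$ with $q\ge1$ and $a_{q-1}\notin S$.

Each of these maps becomes an isomorphism after restriction to $S$.

* If $q=1$, the new edge lies over $a_0\notin S$. Both restrictions consist of the two objects.
* If $q\ge2$, every non-identity cell of dimension at least $2$ has its $1$-target over $a_{q-1}\notin S$. Both restrictions consist of the two objects, together with the source $1$-cell if $a_0\in S$.

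By Lemma 3.2, $Q\to\mathcal O(L^\triangleright)|_S$ is an isomorphism. Applying Lemma 3.2 once more gives
$$E|_S=C\sqcup_{\mathcal O(L)}Q=C\sqcup_{\mathcal O(S)}\mathcal O(S^\triangleright).\qquad∎$$

Call a monomorphism $A\to B$ of simplicial sets *tame* if (1) is a weak equivalence for every $n$-category $C$ and every map $A\to NC$.

**Proposition 3.4.** *For every finite poset $L$, the inclusion $NL\to N(L^\triangleright)$ is tame.*

*Proof.* Fix $NL\to NC$, and form $E$ from its adjoint as above. For a sieve $S\subset L$, put
$$X_S=NC\sqcup_{NS}N(S^\triangleright).$$
These are simplicial subsets of $X_L$, and $S\mapsto X_S$ preserves binary unions and intersections. There are compatible maps $\varphi_S\colon X_S\to N(E|_S)$, and $\varphi_L$ is the map (1). We prove by induction on $|S|$ that $\varphi_S$ is a weak equivalence.

If $S=\varnothing$, then $E|_S=C\sqcup e$ by Lemma 3.3, and $\varphi_S$ is an isomorphism.

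Suppose $S$ has a greatest element. Then $NS\to N(S^\triangleright)$ is a monomorphism between contractible simplicial sets, so $NC\to X_S$ is a weak equivalence. By Lemmas 3.3, 2.2 and 2.1, the map $C\to E|_S$ is a strong deformation retract. Hence $\varphi_S$ is a weak equivalence by two-out-of-three.

Otherwise $S$ has two distinct maximal elements $s$ and $t$. It is the union of the smaller sieves $S'=S\setminus\{s\}$ and $S''=S\setminus\{t\}$. By Lemma 3.1, both the source and the target of $\varphi_S$ are obtained by gluing the pieces for $S'$ and $S''$ along their common simplicial subset for $S'\cap S''$. The induction hypothesis and the gluing lemma finish the proof. ∎

**Proof of Theorem B.** Tame maps have three closure properties.

*Pushouts.* The map (1) for a pushout of $j$ is an instance of the map (1) for $j$.

*Composition.* Let $A\to B$ and $B\to B'$ be tame, and put $C_1=C\sqcup_{c_nA}c_nB$. The map (1) for the composite is
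$$(NC\sqcup_AB)\sqcup_BB'\to NC_1\sqcup_BB'\to N(C_1\sqcup_{c_nB}c_nB').$$
The first arrow is a weak equivalence by left properness of $\mathrm{sSet}$. The second is one by tameness.

*Filtered colimits of arrows.* The functor $N$ preserves filtered colimits, and weak equivalences are stable under them. It follows that tame maps are also closed under transfinite composition.

The map $\mathrm{Sd}\,\partial\Delta^k\to\mathrm{Sd}\,\Delta^k$ is $NL\to N(L^\triangleright)$, where $L$ is the poset of nonempty proper subsets of $[k]$. It is therefore tame. Every monomorphism $j$ is a transfinite composite of pushouts of boundary inclusions, and $\mathrm{Sd}$ preserves colimits. Hence $\mathrm{Sd}\,j$ is tame.

Let $P'\subset P$ be a sieve in a finite poset. Add the missing elements one at a time, always choosing a minimal one $y$. On nerves, each step is a pushout of $NL\to N(L^\triangleright)$ with $L=P_{<y}$. So $NP'\to NP$ is tame. An arbitrary sieve inclusion is the filtered colimit of its intersections with finite subposets. ∎

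## 4. The model structures

Let $\mathrm{sSet}_{\mathsf W}$ be a combinatorial left Bousfield localization of the Kan–Quillen structure, with weak equivalences $\mathsf W$. It is left proper. The class $\mathsf W$ is stable under homotopy colimits, and in particular under filtered colimits.

Theorem A is the case of the following result in which $\mathsf W$ is the class of weak homotopy equivalences.

**Theorem 4.1.** *Let $2\le n\le\infty$ and $m\ge1$. Put $F=c_n\mathrm{Sd}^m$ and $G=\mathrm{Ex}^mN$. There is a left proper combinatorial model structure on $n\text{-Cat}$ with weak equivalences $N^{-1}\mathsf W$, whose fibrations are the maps sent by $G$ to fibrations of $\mathrm{sSet}_{\mathsf W}$. Its cofibrations are generated by the maps $F(\partial\Delta^k\to\Delta^k)$. The adjunction $(F,G)$ is a Quillen equivalence with $\mathrm{sSet}_{\mathsf W}$. If $\mathrm{sSet}_{\mathsf W}$ is right proper, so is this structure.*

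*Proof.* Recall that $\mathrm{Sd}$ preserves monomorphisms, and that there are mutually adjoint natural weak equivalences $\mathrm{Sd}^mX\to X$ and $X\to\mathrm{Ex}^mX$. In particular $G^{-1}\mathsf W=N^{-1}\mathsf W$. This class is stable under filtered colimits. Since $m\ge1$, Theorem B shows that $\mathrm{Sd}^mj$ is tame for every monomorphism $j$.

*Existence.* We apply the transfer theorem [H, Theorem 11.3.2]. Its smallness hypothesis holds by local presentability. By stability under filtered colimits, it remains to show that each pushout $C\to C\sqcup_{FA}FB$ lies in $N^{-1}\mathsf W$ when $A\to B$ is a monomorphism in $\mathsf W$. The nerve of this map factors as
$$NC\to NC\sqcup_{\mathrm{Sd}^mA}\mathrm{Sd}^mB\to N(C\sqcup_{FA}FB).$$
The first arrow is a pushout of a trivial cofibration of $\mathrm{sSet}_{\mathsf W}$. The second is a weak equivalence by tameness.

*Left properness.* Let $C\to C'$ lie in $N^{-1}\mathsf W$. Let $A\to B$ be a monomorphism and $FA\to C$ a map. By tameness, the nerve of $C\sqcup_{FA}FB\to C'\sqcup_{FA}FB$ is weakly equivalent to
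$$NC\sqcup_{\mathrm{Sd}^mA}\mathrm{Sd}^mB\to NC'\sqcup_{\mathrm{Sd}^mA}\mathrm{Sd}^mB.$$
This map lies in $\mathsf W$ by left properness of $\mathrm{sSet}_{\mathsf W}$. Transfinite induction and passage to retracts give the statement for all cofibrations.

*Right properness.* The functor $G$ preserves pullbacks and fibrations, and it preserves and reflects weak equivalences. So right properness is inherited from $\mathrm{sSet}_{\mathsf W}$.

*Quillen equivalence.* Since $G$ preserves and reflects weak equivalences, it suffices to show that each unit
$$X\to\mathrm{Ex}^m\mathrm{Sd}^mX\to\mathrm{Ex}^mNc_n\mathrm{Sd}^mX$$
is a weak equivalence. The first arrow is one, because its composite with the weak equivalence $\mathrm{Ex}^m\mathrm{Sd}^mX\to\mathrm{Ex}^mX$ is the natural map $X\to\mathrm{Ex}^mX$. The second is one by tameness of $\varnothing\to\mathrm{Sd}^mX$, with $C=\varnothing$. ∎

For $2\le n\le n'$, the inclusion $n\text{-Cat}\to n'\text{-Cat}$ commutes with $G$. It is therefore right Quillen, and a Quillen equivalence by two-out-of-three.

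**Remark 4.2 (optimality).** The conclusion of Theorem A forces $Nc_n\mathrm{Sd}^mX\simeq X$. Take the sphere $X=\Delta^2/\partial\Delta^2$.

For $n\ge2$, $c_nX$ is the $2$-category with one object, one $1$-cell, and the monoid $\mathbb N$ of $2$-cells. By the comparison of nerves in [BC], its nerve has the homotopy type $BB\mathbb N\simeq K(\mathbb Z,2)$. So $m=0$ is impossible.

For $n=1$, the category $c_1\mathrm{Sd}X=[1]$ is contractible. So one subdivision does not suffice in $\mathrm{Cat}$.

## 5. Basic localizers

In this section $1\le n\le\infty$. For maps $A\to C\leftarrow B$ of $n$-categories, the comma $n$-category (cf. [AM4]) and the slices are
$$A\downarrow B=A\times_CC^{[1]}\times_CB,\qquad A/c=A\downarrow\{c\}.$$
For ordinary categories these are the usual constructions.

**Definition.** A *basic localizer* of $n\text{-Cat}$ is a class $W$ of maps satisfying the following axioms.

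* **(L1)** $W$ contains the identities and satisfies two-out-of-three. If $ri=1$ and $ir\in W$, then $i\in W$.
* **(L2)** For every object $c$ of an $n$-category $C$, the map $C/c\to e$ lies in $W$.
* **(L3)** If $u\colon A\to B$ is a map over $C$ and all the maps $A/c\to B/c$ lie in $W$, then $u\in W$.
* **(L4)** (Only for $n=\infty$.) $W$ is closed under colimits of sequences in the arrow category.

For $n=1$ this is Grothendieck's definition. For $n=2$, Theorem C and [Ch, Théorème 6.33] show that it is equivalent to Chiche's. Similar axioms for $n=\infty$ are considered in [AM4, §7]. I do not know whether (L4) is redundant.

Call $C$ *aspherical* if $C\to e$ lies in $W$. As in [Ch], our strategy is to connect each $n$-category naturally to a category by maps in $W$, and then apply Cisinski's theorem.

### Homotopy invariance

Let $\phi\le\psi$ be monotone maps $[p]\to[q]$. They define a map $[1]\otimes[p]\to[1]\times[p]\to[q]$. By adjunction we get a transformation
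$$\phi^*\Rightarrow\psi^*\colon C^{[q]}\to C^{[p]}.\tag{3}$$
Its composite with $\mathrm{ev}_t$ is given by restriction to the edge $\phi(t)\le\psi(t)$. In particular, this composite is trivial if $\phi(t)=\psi(t)$. We write $(ab)$ for the map $[1]\to[q]$ with values $a,b$.

The next lemma is a form of a result of [AM4].

**Lemma 5.1.** *Let $A,B,X$ be $n$-categories over $C$. Let $i\colon X_0\to X$ be a strong deformation retract, with retraction $r$ and transformation $\alpha$, neither required to be over $C$.*

1. *If $\alpha\colon ir\Rightarrow1$, then $X_0\downarrow B\to X\downarrow B$ is a deformation retract.*
2. *If $\alpha\colon1\Rightarrow ir$, then $A\downarrow X_0\to A\downarrow X$ is a deformation retract.*
3. *The canonical maps $A\to A\downarrow C$ and $\{1_c\}\to C/c$ are deformation retracts.*

*Proof.* For part 1, let $u\colon X\to C$ be the structure map. Let $p,\gamma,q$ be the projections of $Z=X\downarrow B$ to $X$, $C^{[1]}$ and $B$. The composable transformations $u\alpha p$ and $\gamma$ define a map $\theta\colon Z\to C^{[2]}$. Since $\alpha$ is trivial on $X_0$, the map
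$$(rp,(02)^*\theta,q)\colon Z\to X_0\downarrow B$$
is a retraction.

Applying (3) to $(02)\le(12)$ gives a transformation $(02)^*\theta\Rightarrow\gamma$. Its composite with $\mathrm{ev}_0$ is $u\alpha p$, and its composite with $\mathrm{ev}_1$ is trivial. Together with $\alpha p$ and the trivial transformation of $q$, it defines the required map $Z\otimes[1]\to Z$.

For part 2, argue in the same way, with $\gamma$ followed by the image of $\alpha$, and use $(01)\le(02)$. For part 3, apply (3) to $(00)\le(01)$ and to $(01)\le(11)$ respectively. ∎

**Lemma 5.2.** *Every basic localizer $W$ contains the deformation retracts.*

*Proof.* Suppose first that $Y$ has a transformation from its identity to a constant map with value $z$. This transformation is a section $s$ of the projection $p\colon Y/z\to Y$. By (L2) and two-out-of-three, $sp\in W$. Hence $s\in W$ by (L1), and $Y$ is aspherical.

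Now view $C^{[1]}$ over $C$ through $\mathrm{ev}_1$. Its slice over $c$ is the fibre of $\mathrm{ev}_2\colon C^{[2]}\to C$. Apply (3) to the identity of $[2]$ and the constant map $2$. This gives a transformation from the identity of the fibre to a constant map, so the fibre is aspherical. By (L2) and (L3), $\mathrm{ev}_1\in W$. Since $\mathrm{ev}_0$ and $\mathrm{ev}_1$ have a common section, $\mathrm{ev}_0\in W$ too.

It follows that if there is a transformation $f\Rightarrow g$, then $f\in W$ if and only if $g\in W$. For a deformation retract this gives $ir\in W$, hence $i\in W$. ∎

### A resolution by orientals

Let $I$ be a small category and $F\colon I\to n\text{-Cat}$ a functor. The Grothendieck construction $\int F$ is the $n$-category over $I$ with objects $(i,x)$, for $x$ an object of $F(i)$, and with homs
$$\Big(\int F\Big)\big((i,x),(j,x')\big)=\coprod_{f\colon i\to j}F(j)\big(F(f)x,x'\big).$$
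A cocone from $F$ to $C$ induces a map $\int F\to C$. For any $Y\to C$, we then have $(\int F)\times_CY=\int(F\times_CY)$.

The slice $(\int F)/i=(\int F)\times_I(I/i)$ contains $F(i)$ as a deformation retract. The retraction sends $(j,x,g\colon j\to i)$ to $F(g)x$, and is natural in $i$ and $F$. The transformation comes from the strict natural transformation with components $(g,1)$. By Lemma 5.2 and (L3), for every basic localizer $W$:

$$\text{if all maps }F(i)\to F'(i)\text{ of a natural transformation lie in }W,\text{ so does }\textstyle\int F\to\int F'.\tag{4}$$

For an $n$-category $C$, let $I_C$ be the category whose objects are the maps $\sigma\colon\mathcal O_k\to C$, for $k\ge0$, and whose morphisms are *all* $n$-functors over $C$. Write $\mathcal O_\sigma$ for the source of $\sigma$, and put $TC=\int_{\sigma\in I_C}\mathcal O_\sigma$. There are natural maps
$$I_C\xleftarrow{\ \pi_C\ }TC\xrightarrow{\ \varepsilon_C\ }C.$$
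By Lemmas 2.2 and 5.2, the $\mathcal O_k$ are aspherical. So by (4), $\pi_C$ lies in every basic localizer.

**Lemma 5.3.** *For every map $Y\to C$, the maps*
$$\operatorname*{hocolim}_{\sigma\in I_C}N(\mathcal O_\sigma\times_CY)\to NY\qquad\text{and}\qquad N(TC\times_CY)\to NY$$
*are weak homotopy equivalences. In particular, $\varepsilon_C$ is a Thomason equivalence.*

*Proof.* We use the following criterion. Let $U\colon I\to\mathrm{sSet}$ have a cocone to $X$. Suppose that for each $x\in X_q$, the category of pairs $(i,z)$, with $z\in U(i)_q$ over $x$, has an initial object. Then $\operatorname{hocolim}U\to X$ is a weak equivalence. Indeed, it is the diagonal of a bisimplicial map which, in degree $q$, projects the disjoint union of the nerves of these categories to $X_q$.

Put $F(\sigma)=\mathcal O_\sigma\times_CY$, so that $\int F=TC\times_CY$. As in Thomason's homotopy colimit theorem [T1], consider the commutative square
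$$\begin{array}{ccc}
\operatorname{hocolim}_\sigma N\big((\int F)/\sigma\big)&\longrightarrow&\operatorname{hocolim}_\sigma NF(\sigma)\\
\downarrow&&\downarrow\\
N\int F&\longrightarrow&NY.
\end{array}$$
The top map is induced by the retractions above, so it is a weak equivalence.

The criterion applies to both vertical maps. On the left, a simplex lying over $\sigma_0\to\dots\to\sigma_q$ gives the category of objects of $I_C$ under $\sigma_q$. On the right, a simplex $\mathcal O_q\to Y$ gives the category of objects of $I_C$ under the composite $\mathcal O_q\to Y\to C$. Hence all four maps are weak equivalences. ∎

### The classification

For a basic localizer $V$ of $\mathrm{Cat}$, let $V_\Delta$ be the class of simplicial maps whose induced functor on categories of simplices lies in $V$. We use the following results of Cisinski [C2]; see [A, Théorèmes 2.4 and 2.5].

* The class $V_\Delta$ contains the weak homotopy equivalences, and $V$ consists of the functors whose nerve lies in $V_\Delta$.
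* The map $V\mapsto V_\Delta$ identifies the accessible basic localizers with the classes of weak equivalences of the combinatorial left Bousfield localizations of $\mathrm{sSet}$.

Any set of maps in $V_\Delta$ lies in $V'_\Delta$ for some accessible $V'\subset V$. So $V_\Delta$ is always stable under homotopy colimits and filtered colimits. Let $V^{(n)}$ be the class of $n$-functors whose nerve lies in $V_\Delta$.

**Proposition 5.4.** *The class $V^{(n)}$ is a basic localizer of $n\text{-Cat}$, and $V^{(n)}\cap\mathrm{Cat}=V$. In particular, the Thomason equivalences form a basic localizer.*

For the Thomason equivalences, axiom (L3) is a form of the higher Quillen Theorem A of Ara and Maltsiniotis [AM4].

*Proof.* Axioms (L1) and (L4), and the formula for the intersection, follow from the facts just recalled. Axiom (L2) follows from Lemma 5.1(3).

For (L3), let $A$ be an $n$-category over $C$. Apply Lemma 5.1(3), and apply Lemma 5.3 to the second projection $A\downarrow C\to C$. We obtain weak equivalences
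$$NA\to N(A\downarrow C)\leftarrow\operatorname*{hocolim}_{\sigma\in I_C}N(A\downarrow\mathcal O_\sigma).$$
For $\sigma\colon\mathcal O_k\to C$, the map $A/\sigma(k)\to A\downarrow\mathcal O_\sigma$ is a Thomason equivalence, by Lemmas 2.2(3) and 5.1(2). All these maps are natural in $A$.

So if every $A/c\to B/c$ lies in $V^{(n)}$, then so does every $A\downarrow\mathcal O_\sigma\to B\downarrow\mathcal O_\sigma$. Stability under homotopy colimits shows that $A\to B$ lies in $V^{(n)}$. ∎

**Proposition 5.5.** *Every basic localizer $W$ of $n\text{-Cat}$ contains the Thomason equivalences.*

*Proof.* An intersection of basic localizers is a basic localizer. So we may assume that $W$ consists of Thomason equivalences. The class $W\cap\mathrm{Cat}$ is a basic localizer of $\mathrm{Cat}$. By Cisinski's minimality theorem [C1], it contains all Thomason equivalences between categories.

Both $\pi_C$ and $\varepsilon_C$ are Thomason equivalences, and $\pi_C\in W$. Hence, if $u$ is a Thomason equivalence, then $I_u\in W$, and therefore $Tu\in W$.

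Call $C$ *resolved* if $\varepsilon_C\in W$. We record four facts.

**(a)** A Thomason equivalence $u$ between resolved objects lies in $W$. This follows from $Tu\in W$ and the naturality of $\varepsilon$.

**(b)** If $C\to C'$ lies in $W$, then $C$ is resolved if and only if $C'$ is. The reason is the same.

**(c)** Every ordinary category $C$ is resolved. Indeed, $\varepsilon_C$ factors as
$$TC\to\int_\sigma\tau_1\mathcal O_\sigma\to C.$$
The first map lies in $W$ by (4), since $\mathcal O_k$ and $\tau_1\mathcal O_k=[k]$ are aspherical. The second is then a Thomason equivalence between categories.

**(d)** If all the $F(i)$ are resolved, so is $\int F$. Indeed, both maps in
$$\int_i F(i)\leftarrow\int_i TF(i)\to\int_i I_{F(i)}$$
lie in $W$ by (4). The last term is a category, so (b) and (c) apply.

By (a), it suffices to prove that every $C$ is resolved. We first treat $d$-categories, for finite $d\le n$, by induction on $d$. The case $d=1$ is (c).

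Let $C$ be a $d$-category with $d\ge2$, and let $c$ be an object of $C$. Then
$$(TC)/c=TC\times_C(C/c)=\int_\sigma(\mathcal O_\sigma/c).$$
By Lemmas 2.2(2) and 5.1(1), $\mathcal O_\sigma/c$ contains $\{\sigma(0)\}\downarrow\{c\}$ as a deformation retract. By (F3) the latter is a $(d-1)$-category, so it is resolved by induction. Lemma 5.2, (b) and (d) now show that $(TC)/c$ is resolved.

The slice $C/c$ is resolved by (L2), (b) and (c). The map $(TC)/c\to C/c$ is a Thomason equivalence by Lemma 5.3, so it lies in $W$ by (a). Axiom (L3) gives $\varepsilon_C\in W$, which completes the induction.

Finally let $n=\infty$. Write $C$ as the increasing union of its underlying $d$-categories $C_{\le d}$. Every map $\mathcal O_k\to C$ factors through some $C_{\le d}$, so $TC$ is the union of the $TC_{\le d}$. Hence $\varepsilon_C\in W$ by (L4). ∎

**Proof of Theorem C.** Propositions 5.4 and 5.5 give minimality. Proposition 5.4 also shows that $W\mapsto W\cap\mathrm{Cat}$ is surjective. By Proposition 5.5, every basic localizer $W$ contains all the maps $\pi_C$ and $\varepsilon_C$. Therefore
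$$u\in W\iff I_u\in W\cap\mathrm{Cat}.\tag{5}$$
This proves injectivity. The inverse bijection is $V\mapsto V^{(n)}$. ∎

**Proof of Corollary D.** Put $V=W\cap\mathrm{Cat}$. By Theorem C and (5), a set of maps $u$ generates $W$ if and only if the maps $I_u$ generate $V$. Also, any set of functors generating $V$ generates $W$. So $W$ is accessible if and only if $V$ is. Theorem 4.1 with $\mathsf W=V_\Delta$ now gives the model structures and the Quillen equivalences.

A basic localizer contains $C\to e$ exactly when it contains $I_C\to e$. Hence $W$ is generated by a set of maps to $e$ if and only if $V$ is. By a theorem of Cisinski (see [A, Théorème 6.2]), this condition on $V$ is equivalent to right properness of $\mathrm{sSet}_{V_\Delta}$. It is also equivalent to right properness of the structure on $\mathrm{Cat}$ transferred from $\mathrm{sSet}_{V_\Delta}$ along $\mathrm{Ex}^2N$.

If the condition holds, $n\text{-Cat}$ is right proper by Theorem 4.1. Conversely, suppose $n\text{-Cat}$ is right proper. Right properness depends only on the weak equivalences [R, §2], so we may take $m=2$. The inclusion $\mathrm{Cat}\to n\text{-Cat}$ preserves pullbacks and fibrations, and it preserves and reflects weak equivalences. So $\mathrm{Cat}$ is right proper, and the condition holds. ∎
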